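\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniqueness of weak solutions for focusing mKdV]{Uniqueness of weak solutions of the focusing modified Korteweg-de Vries equation without a priori bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real distributional solution of the focusing modified Korteweg-de Vries equation is determined by its initial datum. The only local hypothesis is that $u^3$ be locally integrable in space-time. This is the condition needed to write the equation, and it is supercritical for the scaling. No Sobolev norm is assumed to stay bounded in time, and the datum may be any distribution. A mild growth condition at spatial infinity covers both the line and the circle. We also prove that an approximate solution whose error in the flux is small in $L^1_{x,t}$ stays close to the exact solution, with no bound assumed on its size.
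\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Cauchy problem for the focusing modified Korteweg-de Vries (mKdV) equation
\begin{equation}\label{mKdV}
\left\{\begin{array}{l}\partial_tu+\partial_x^3u+2\partial_x(u^3)=0\,,\\ u(\cdot,0)=u_0\,,\end{array}\right.
\end{equation}
with a real unknown $u(x,t)$. The coefficient $2$ is a normalization. Solutions on the circle $\T=\R/\mathbb Z$ are viewed as periodic solutions on the line.

Kenig, Ponce and Vega \cite{KPV1} solved \eqref{mKdV} by contraction in $H^s(\R)$ for $s\ge\frac14$, and showed in \cite{KPV2} that the flow is not uniformly continuous below this index. Using complete integrability, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} extended the flow continuously to $H^s(\R)$ in the whole subcritical range $s>-\frac12$. Forlano \cite{Fo} did the same in $H^s(\T)$ for $0\le s<\frac12$. These theorems give uniqueness in an auxiliary space, or among limits of smooth solutions. They do not say whether the equation has other solutions.

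This is the problem of unconditional uniqueness, which goes back to Kato \cite{Ka2}. For the KdV equation it was solved in $L^2$ by Zhou \cite{Zh} and by Babin, Ilyin and Titi \cite{BIT}. For mKdV of either sign, Molinet, Pilod and Vento proved uniqueness in $L^\infty_tH^s(\R)$ for $s>\frac13$ \cite{MPV1}, and then on the circle for $s\ge\frac13$ \cite{MPV2}. Kwon, Oh and Yoon \cite{KOY} reached $s>\frac14$ on the line. To our knowledge these are the best results in the literature for \eqref{mKdV}. For the defocusing equation, Ouyang \cite{Ou} recently proved uniqueness in $C_tL^2(\R)$ of solutions defined through the Green function of the Lax operator, building on work of Klaus, Koch and Liu \cite{KKL}. That argument relies on the real Miura map, which the focusing equation lacks. In the other direction, Gismondi, Ma, Pathak and Radu \cite{GMPR} found non-unique periodic solutions when the nonlinearity need not be integrable and is defined by its Fourier expansion.

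Each of these uniqueness theorems assumes that a subcritical norm of the solution stays bounded in time. The notion of solution in \cite[Definition 1.1]{MPV1} asks for much less, namely $u\in L^3(\R\times(0,T))$. Our purpose is to show that, for the focusing equation, nothing more is needed. We work in the following larger class.

\begin{definition}\label{def}
Let $T>0$ and let $u_0\in\mathcal D'(\R)$ be real. A real function $u\in L^3_{loc}(\R\times[0,T])$ is a weak solution of \eqref{mKdV} if
\begin{equation}\label{weak}
\int_0^T\!\!\int_\R\big[(\phi_t+\phi_{xxx})u+2\phi_xu^3\big]\,dx\,dt+\langle u_0,\phi(\cdot,0)\rangle=0
\end{equation}
for all $\phi\in C_c^\infty(\R\times(-\infty,T))$. It has subquadratic growth if there are $C>0$ and $\gamma<2$ such that
\begin{equation}\label{growth}
\int_0^T\!\!\int_{-R}^Ru^2\,dx\,dt\le CR^\gamma\qquad\text{for all }R\ge1\,.
\end{equation}
\end{definition}

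\begin{remark}\label{rem}
By \eqref{weak}, $u(t)=u_0-\partial_x\int_0^t(u_{xx}+2u^3)\,dt'$ for almost every $t$. We use this formula to define $u(t)$ for every $t$, so that $u\in C([0,T];\mathcal D'(\R))$. Condition \eqref{growth} only concerns spatial infinity. It holds if $u\in L^3(\R\times(0,T))$, if $u\in L^2_tL^p_x$ for some $2\le p\le\infty$, and for every periodic weak solution.
\end{remark}

\begin{theorem}\label{main}
Two weak solutions of \eqref{mKdV} with subquadratic growth and the same initial datum $u_0\in\mathcal D'(\R)$ are equal.
\end{theorem}

Under the scaling $u\mapsto\lambda u(\lambda x,\lambda^3t)$, the $L^3_{x,t}$ norm behaves like that of $L^\infty_t\dot H^{-5/6}_x$, whereas the critical index is $-\frac12$. Theorem \ref{main} is thus a uniqueness result in a supercritical class: its hypotheses allow the nonlinearity to dominate the dispersion on arbitrarily small scales. It implies in particular that a weak solution with subquadratic growth and Schwartz datum is smooth. More generally, we have the following.

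\begin{corollary}\label{cor}
\underline{\it The line:} Let $s>-\frac12$ and $u_0\in H^s(\R)$. Then \eqref{mKdV} has exactly one weak solution with subquadratic growth. It is the solution constructed in \cite{HKV}, and so belongs to $C([0,T];H^s(\R))$.

\noindent\underline{\it The circle:} If \eqref{mKdV} has a weak solution $u\in L^3(\T\times(0,T))$, then $u_0\in L^2(\T)$. The solution is unique, belongs to $C([0,T];L^2(\T))$, and conserves the $L^2$ norm.
\end{corollary}

\begin{remark}
As special cases, uniqueness holds in $L^\infty_tH^s$ for all $s\ge\frac16$, on $\R$ and on $\T$. This is the full range in which $H^s\subset L^3$. The weak solutions obtained from $L^2(\R)$ data by Kato's smoothing effect \cite{Ka1} are also unique. Finally, the substitution $u(x,t)=c+w(x-6c^2t,t)$ transfers Theorem \ref{main} to the focusing Gardner equation $w_t+w_{xxx}+(6cw^2+2w^3)_x=0$.
\end{remark}

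One motivation given in \cite{MPV1} for unconditional uniqueness is to pass to the limit in perturbed equations. This normally requires uniform bounds on the approximate solutions. Our second result requires none.

\begin{theorem}\label{stab}
Let $T>0$, let $u_0\in\mathcal S(\R)$ be real and let $u$ be the Schwartz solution of \eqref{mKdV}. There exist $C>0$ and $\eps_0\in(0,1)$, depending only on $u_0$ and $T$, with the following property. If $v\in C^1([0,T];\mathcal S(\R))$ and $r\in C([0,T];\mathcal S(\R))$ are real, $0<\eps\le\eps_0$, and
\[
\partial_tv+\partial_x^3v+2\partial_x(v^3)=\partial_xr\,,\qquad v(\cdot,0)=u_0\,,\qquad \|r\|_{L^1(\R\times(0,T))}\le\eps\,,
\]
then
\begin{equation}\label{stab.1}
\sup_{0\le t\le T}\int_\R\sin^2\Big(\int_{-\infty}^x(v-u)(y,t)\,dy\Big)\,dx\le\frac{C}{|\log\eps|^{1/3}}\,.
\end{equation}
\end{theorem}

Equation \eqref{mKdV} describes a motion of plane curves with curvature $2u$ \cite{GP}. The integral in \eqref{stab.1} is a quarter of the squared $L^2$ distance between the unit tangents of the two curves.

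\medskip
To prove Theorem \ref{main}, we write the Lax pair in terms of the unit tangent of this curve, which is bounded however large $u$ is. The Lax pair can then be solved for every weak solution. Its fundamental matrix $\Psi(x,t;z)$ is entire in the spectral parameter $z$ and unitary for imaginary $z$. Given two solutions, we show that $D=\widetilde\Psi\Psi^{-1}$ satisfies $\log\|D\|=o(|z|)$ on three rays. The Phragm\'en-Lindel\"of principle then forces $D=\Id$.

The difficulty is that large $z$ probes small scales, where a supercritical bound gives no perturbative control. We avoid it by computing asymptotics only along lines. At almost every time, the spatial equation is close to the free one, for $z$ outside a small exceptional set. At almost every position, the same is true of the time equation. On such a line the correction to the growth rate is a priori of size $|z|\int u^2\,dt$, which is just too large, but its coefficient vanishes. We obtain this cancellation from the constant solutions of \eqref{mKdV}.

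Several ingredients are classical. The Lax pair is that of \cite{ZS,AKNS}, in the gauge of Zakharov and Takhtadzhyan \cite{ZT}. The regularization is in the spirit of DiPerna and Lions \cite{DL}, and Lemma \ref{trans} rests on the first trace formula of \cite{ZS}. Proving uniqueness by the Phragm\'en-Lindel\"of principle is standard in inverse spectral theory, see for instance \cite{Be}. For regular solutions, the evolution of Weyl functions has been used to study uniqueness by Sakhnovich \cite{Sa}. Chapouto, Killip and Vi\c san \cite{CKV} used the Lax operator to prove uniqueness of bounded solutions of KdV.

We do not treat the defocusing equation. There the unit tangent is replaced by $e^{\pm2W}$ with $W_x=u$, and these functions are not stable under $L^1$ perturbations of $W$. For example, $W_n=\frac12(\log n)1_{[0,1/n]}$ tends to $0$ in $L^1$, while $e^{2W_n}\to1+\delta_0$. Nor do we claim that the exponents in \eqref{growth} and \eqref{stab.1} are optimal.

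\medskip
Section \ref{SecLax} fixes the notation and constructs $\Psi$. Sections \ref{Sectime} and \ref{Secpos} contain the estimates at fixed time and at fixed position. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{Secmain}, and Theorem \ref{stab} in Section \ref{Secstab}.

\section{Notation and the Lax pair for weak solutions}\label{SecLax}

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ for some constant $C$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. The Hermitian norm on $\C^2$ is $|\cdot|$, the canonical basis is $(e_1,e_2)$, and $\|\cdot\|$ is the operator norm. Recall that a $2\times2$ matrix of determinant $1$ has the same norm as its inverse. We set
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
so that $J^2=-\Id$, $\sigma J=-J\sigma$, and $e^{wJ}$ is a rotation for real $w$. We fix an even function $0\le\eta\in C_c^\infty(-1,1)$ of integral $1$, and put $\eta_\ell=\ell^{-1}\eta(\cdot/\ell)$.

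For $\rho\ge1$ and $\theta\in\{0,\frac\pi4,-\frac\pi4\}$ we always denote
\[
\ell=\frac1{16\rho}\,,\qquad\Delta=\Big\{z\in\C:\ |z-\rho e^{i\theta}|\le\frac\rho{10}\Big\}\,.
\]
On $\Delta$ we have
\begin{equation}\label{disc}
|z|\le2\rho\,,\qquad\re z\ge\rho/2\,,\qquad|\re z^3|\ge\rho^3/4\,.
\end{equation}
Moreover $\re z^3$ is positive if $\theta=0$ and negative if $\theta=\pm\frac\pi4$.

\subsection{The Lax pair}
To a real function $W$ with $W_x=u$ we associate
\begin{equation}\label{SB}
\begin{split}
S&=e^{-WJ}\sigma e^{WJ}=\sigma e^{2WJ}\,,\\
B&=-4z^3S-4z^2uJ-2zu_xSJ-2zu^2S\,.
\end{split}
\end{equation}
The matrices $S$ and $SJ$ are real, symmetric and traceless, and
\begin{equation}\label{alg}
S^2=\Id\,,\qquad SJ=-JS\,,\qquad S_x=2uSJ\,,\qquad S_t=2W_tSJ\,.
\end{equation}
In particular $zS$ and $B$ are traceless, and they are skew-Hermitian for $z\in i\R$. The first equation of the Lax pair is
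\begin{equation}\label{laxx}
\varphi_x=zS\varphi\,.
\end{equation}
In terms of $\psi=e^{WJ}\varphi$, which has the same norm as $\varphi$, it reads
\begin{equation}\label{ZS}
\psi_x=(z\sigma+uJ)\psi\,.
\end{equation}
Since $\partial_x|\varphi|^2=2\re z\,\langle S\varphi,\varphi\rangle$ and $\|S\|=1$, solutions of \eqref{laxx} obey two bounds that do not involve $u$:
\begin{gather}
|\varphi(x)|\le e^{|\re z||x-y|}|\varphi(y)|\,,\label{hor}\\
|\varphi(x)-\varphi(y)|\le(e^{1/8}-1)|\varphi(y)|\qquad\text{if }|z||x-y|\le\tfrac18\,.\label{hor2}
\end{gather}

\begin{lemma}
Assume that $W$ and $\varphi$ are absolutely continuous in $t$ with values in smooth functions of $x$, and that \eqref{laxx} holds. Let $r=W_t+u_{xx}+2u^3$. Then
\begin{gather}
zS_t-B_x+z[S,B]=2zrSJ\,,\label{curv}\\
(\partial_x-zS)(\varphi_t-B\varphi)=2zrSJ\varphi\,,\label{defect}\\
B\varphi=-\varphi_{xxx}-3z^2\varphi_x-6z^2uJ\varphi-6zu^2S\varphi\,.\label{Bphi}
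\end{gather}
\end{lemma}

\begin{proof}
From \eqref{alg} we get
\begin{align*}
B_x&=-8z^3uSJ-4z^2u_xJ-2z(u_{xx}+2u^3)SJ\,,\\
z[S,B]&=-8z^3uSJ-4z^2u_xJ\,.
\end{align*}
This gives \eqref{curv}, and \eqref{defect} follows by differentiating \eqref{laxx} in $t$. Differentiating \eqref{laxx} twice in $x$ yields $\varphi_{xxx}=(z^3S-2z^2uJ+2zu_xSJ-4zu^2S)\varphi$, which implies \eqref{Bphi}.
\end{proof}

\subsection{The fundamental matrix of a weak solution}
Let $u$ be a weak solution. We fix a real primitive $W_0$ of $u_0$ and define
\begin{equation}\label{defW}
W(t)=W_0-\int_0^t(u_{xx}+2u^3)\,dt'\in C([0,T];\mathcal D'(\R))\,.
\end{equation}
By Remark \ref{rem}, $W_x(t)=u(t)$ for every $t$. Whenever $u(t)\in L^2_{loc}$, and so for almost every $t$, $W(t)$ is a continuous function and $S(t)$ is defined by \eqref{SB}.

\begin{proposition}\label{Psi}
There is a continuous map $\Psi:\R\times[0,T]\times\C\to SL_2(\C)$ with the following properties.

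(a) $\Psi$ is entire in $z$, unitary for $z\in i\R$, and equal to $\Id$ at $z=0$.

(b) $\Psi_x=zS\Psi$ at each time for which $u(t)\in L^2_{loc}$. In $\mathcal D'(\R\times(0,T))$,
\begin{equation}\label{laxt}
\Psi_t+\Psi_{xxx}+3z^2\Psi_x+6z^2uJ\Psi+6zu^2S\Psi=0\,.
\end{equation}

(c) For all $(x,t)$, $\rho\ge1$ and $|z|\le2\rho$,
\begin{equation}\label{crude}
\log\|\Psi(x,t;z)\Psi(x,0;z)^{-1}\|\lesssim(1+T)\rho^3+\rho^2\int_0^T\!\!\int_{x-\ell}^{x+\ell}u^2\,.
\end{equation}

(d) For two weak solutions with the same datum and the same $W_0$, the matrices $\Psi$ can be chosen to agree at $t=0$.
\end{proposition}

\begin{proof}
Let $W^\eps=\eta_\eps*W$ and $u^\eps=\eta_\eps*u$, where the convolution is in $x$. Define $S^\eps$ and $B^\eps$ from $W^\eps$ by \eqref{SB}. Since $u\in L^3_{loc}$,
\[
r^\eps:=W^\eps_t+u^\eps_{xx}+2(u^\eps)^3=2(u^\eps)^3-2\eta_\eps*(u^3)\longrightarrow0\quad\text{in }L^1_{loc}(\R\times[0,T])\,.
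\]
We define $\Psi^\eps$ by solving $\Psi^\eps_t=B^\eps\Psi^\eps$ on the line $x=0$ with $\Psi^\eps(0,0)=\Id$, and then $\Psi^\eps_x=zS^\eps\Psi^\eps$ at each time. It has determinant $1$ and satisfies (a). By \eqref{defect}, Duhamel's formula in $x$ and \eqref{hor},
\begin{equation}\label{Psi.1}
\Psi^\eps_t=(B^\eps+\mathcal E^\eps)\Psi^\eps\,,\qquad\|\mathcal E^\eps(x,t)\|\le2|z|e^{2|z||x|}\int_{-|x|}^{|x|}|r^\eps(y,t)|\,dy\,.
\end{equation}

Fix $x$, $|z|\le2\rho$ and $\xi\in\C^2$. Let $\varphi=\Psi^\eps\xi$, $\Phi(t)=(\eta_\ell*\varphi)(x,t)$ and $I=[x-\ell,x+\ell]$. By \eqref{hor2}, $|\varphi(y,t)|\sim|\Phi(t)|$ for $y\in I$. We insert \eqref{Bphi} in \eqref{Psi.1} and move the $x$-derivatives onto $\eta_\ell$. Using $\rho|u^\eps|\le\rho^2+|u^\eps|^2$, we find
\begin{equation}\label{Psi.2}
|\Phi'(t)|\lesssim\Big(\rho^3+\rho^2\int_I|u^\eps|^2+\sup_I\|\mathcal E^\eps\|\Big)|\Phi(t)|\,.
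\end{equation}
Gronwall's lemma gives \eqref{crude} for $\Psi^\eps$, up to an additive error that tends to $0$ with $\eps$, locally uniformly in $(x,z)$.

Hence, as $\eps\to0$, the family $\Psi^\eps$ is bounded on compact sets. It is then equicontinuous in $x$ by \eqref{laxx}, and in $z$ by Cauchy's estimates. For each fixed $\rho$, the bracket in \eqref{Psi.2} converges in $L^1(0,T)$, so $\eta_\ell*\Psi^\eps$ is equicontinuous in $t$. As $\Psi^\eps-\eta_\ell*\Psi^\eps=O(\ell)$ on compact sets and $\ell$ is arbitrarily small, $\Psi^\eps$ is equicontinuous in $t$ as well. A subsequence therefore converges locally uniformly to some $\Psi$, which satisfies (a) and (c).

If $u(t)\in L^2_{loc}$, then $S^\eps(t)\to S(t)$ locally uniformly. Also $\|S^\eps\|=1$, and $u^\eps\to u$ in $L^2_{loc}(\R\times[0,T])$. So (b) follows by passing to the limit in \eqref{laxx} and in \eqref{Psi.1}, the latter being rewritten by means of \eqref{Bphi}. Finally, $\Psi^\eps(\cdot,0)$ depends only on $W_0$. Taking the same subsequence for the two solutions gives (d).
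\end{proof}

By continuity, \eqref{hor} and \eqref{hor2} hold for $\varphi=\Psi\xi$ at every time.

\section{Estimates at fixed time}\label{Sectime}

In this section $q$ is a real function of $x$, and we study
\begin{equation}\label{ZSq}
\psi_x=(z\sigma+qJ)\psi\,,\qquad\lambda:=\re z>0\,.
\end{equation}
Its solutions satisfy \eqref{hor}. We first show that the maximal growth allowed by \eqref{hor} is nearly attained for most $z$.

\begin{lemma}\label{trans}
Let $L>0$ and $M=\int_{-L}^0q^2<\infty$. Write the solution of \eqref{ZSq} with $\psi(-L)=e_1$ as $e^{z(x+L)}(a(x;z),b(x;z))$. Then, for $-L\le x\le0$,
\begin{equation}\label{trans.1}
|a|\le1\,,\qquad|a-1|\le\frac M{2\lambda}\,,\qquad|b|^2\le\frac M{4\lambda}\,.
\end{equation}
Moreover, for $1\le p<\infty$, the function $h(z)=-\log|a(0;z)|$ satisfies
\begin{equation}\label{trans.2}
\Big(\frac1{|\Delta|}\int_\Delta h^p\Big)^{1/p}\le C_p\frac M\rho\,.
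\end{equation}
\end{lemma}

\begin{proof}
The bound $|a|\le1$ follows from \eqref{hor}. We have
\begin{equation}\label{volt}
a(x)=1+\int_{-L}^xqb\,dy\,,\qquad b(x)=-\int_{-L}^xe^{-2z(x-y)}q(y)a(y)\,dy\,.
\end{equation}
Young's inequality gives $\|b\|_{L^2(-L,0)}\le\sqrt M/(2\lambda)$, and the rest of \eqref{trans.1} follows from the Cauchy-Schwarz inequality.

The function $a(0;\cdot)$ is holomorphic in the right half-plane, bounded by $1$ and not identically zero. Let $w_n$ be its zeros. By the canonical factorization \cite[Chapter II]{Ga}, there are a measure $\nu\ge0$ on $\R$ and a number $\beta\ge0$ such that
\[
h(z)=\sum_ng_{w_n}(z)+\int_\R\frac{\re z}{|z-i\tau|^2}\,d\nu(\tau)+\beta\re z\,,
\]
where
\[
g_w(z)=\log\Big|\frac{z+\bar w}{z-w}\Big|=\frac12\log\Big(1+\frac{4\re z\re w}{|z-w|^2}\Big)\,.
\]
Multiply by $z$ and let $z\to+\infty$ along the real axis. By \eqref{trans.1} and Fatou's lemma,
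\[
\beta=0\qquad\text{and}\qquad2\sum_n\re w_n+\nu(\R)\le M/2\,.
\]
Now let $z\in\Delta$. The Poisson kernel above is at most $2/\rho$. If $\re w\le\rho/4$, then $|z-w|\ge\rho/4$, so $g_w(z)\lesssim\re w/\rho$. If $\re w>\rho/4$, the inequality $\log(1+cX)\le c\log(1+X)$, valid for $c\ge1$, gives
\[
g_w(z)\lesssim\frac{\re w}\rho\log\Big(1+\frac{\rho^2}{|z-w|^2}\Big)\,.
\]
In both cases the $L^p$ mean of $g_w$ over $\Delta$ is at most $C_p\re w/\rho$. Minkowski's inequality yields \eqref{trans.2}.
\end{proof}

\begin{proposition}\label{weyl}
Let $1\le\gamma<2$ and assume that $\int_{-L}^Lq^2\lesssim L^\gamma$ for $L\ge1$. Fix $\alpha>2$ such that $\alpha(\gamma-1)<2$, and let $R$ be the power of $2$ in $[\rho^\alpha,2\rho^\alpha)$. For $\rho$ large, there is a set $\mathcal N\subset\Delta$ with $|\mathcal N|\le\rho^{-3}|\Delta|$ such that the following holds for $z\in\Delta\setminus\mathcal N$.

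(a) There are nonzero solutions $\psi^\pm$ of \eqref{ZSq} with $|\psi^\pm(\pm R)|\le e^{-\frac9{10}\lambda R}|\psi^\pm(0)|$.

(b) Every solution $\psi=(\psi_1,\psi_2)$ of \eqref{ZSq} satisfies
\begin{align*}
|\psi(-R)|\le|\psi(0)|&\quad\Longrightarrow\quad|\psi_2(0)|\le\tfrac12|\psi_1(0)|\,,\\
|\psi(R)|\le|\psi(0)|&\quad\Longrightarrow\quad|\psi_1(0)|\le\tfrac12|\psi_2(0)|\,.
\end{align*}
\end{proposition}

\begin{proof}
If $\psi$ solves \eqref{ZSq}, then $J\psi(-x)$ solves it with potential $-q(-x)$. So it is enough to treat the left half-line.

For dyadic $L\in[1,R]$, let $h_L$ be the function given by Lemma \ref{trans}. By Chebyshev's inequality, the proportion of $\Delta$ on which $h_L(z)>\lambda L/10$ is at most
\[
\big(C_p'L^{\gamma-1}\rho^{-2}\big)^p\le\big(2C_p'\rho^{\alpha(\gamma-1)-2}\big)^p\,.
\]
There are $O(\log\rho)$ values of $L$. If $p$ is fixed large enough, the union of these sets has proportion at most $\rho^{-4}$ for large $\rho$. Let $z$ lie outside this union, and let $H_L\in SL_2(\C)$ be the matrix that sends $\psi(0)$ to $\psi(-L)$. For all dyadic $L\in[1,R]$,
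\[
\|H_L\|=\|H_L^{-1}\|\ge e^{\lambda L-h_L(z)}\ge e^{\frac9{10}\lambda L}\,.
\]
The smaller singular value of $H_R$ is $\|H_R\|^{-1}$, which proves (a).

For (b), let $\xi=\psi(0)$ be a unit vector. We claim that
\begin{equation}\label{weyl.1}
|H_{2L}\xi|\le1\quad\Longrightarrow\quad|H_L\xi|\le1\qquad\text{for dyadic }1\le L\le R/2\,.
\end{equation}
Decompose $\xi=\xi'+\xi''$ along the contracted and the expanded singular directions of $H_{2L}$. Then $|H_{2L}\xi'|\le\|H_{2L}\|^{-1}$. The images of $\xi'$ and $\xi''$ are orthogonal, so the hypothesis gives $|\xi''|\le\|H_{2L}\|^{-1}$. By \eqref{hor},
\[
|H_L\xi|\le e^{\lambda L}|H_{2L}\xi'|+e^{\lambda L}|\xi''|\le2e^{-\frac45\lambda L}\le1\,,
\]
which is \eqref{weyl.1}. Starting from $|H_R\xi|\le1$, we arrive at $|\psi(-1)|\le1$. The Wronskian of $\psi$ with the solution of Lemma \ref{trans} for $L=1$ is constant. Hence
\[
|\psi_1(0)b(0)-\psi_2(0)a(0)|\le e^{-\lambda}\,.
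\]
By \eqref{trans.1} this implies $|\psi_2(0)|\lesssim\rho^{-1/2}$, and (b) follows.
\end{proof}

\section{Estimates at fixed position}\label{Secpos}

Let $u$ be a weak solution. We say that $x_0$ is a \emph{Lebesgue position} of $u$ if there is $f\in L^3(0,T)$ such that
\begin{equation}\label{leb}
\lim_{\ell\to0}\int_0^T\!\!\int_{-1}^1|u(x_0+\ell y,t)-f(t)|^3\,dy\,dt=0\,.
\end{equation}
Almost every $x_0$ has this property, by the Lebesgue differentiation theorem applied to $u\in L^3_{loc}(\R;L^3(0,T))$. The next estimate is the main step in the proof of Theorem \ref{main}.

\begin{proposition}\label{vert}
Let $x_0$ be a Lebesgue position and let $t_*\in(0,T]$ be such that $u(t_*)\in L^3_{loc}$. Set $(j,k)=(1,2)$ if $\theta=0$ and $(j,k)=(2,1)$ if $\theta=\pm\frac\pi4$. Let $z\in\Delta$ and $\varphi=\Psi\xi$ with $\xi\ne0$. Assume that $\psi=e^{WJ}\varphi$ satisfies $|\psi_k|\le\frac12|\psi_j|$ at $(x_0,t_*)$. Then
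\begin{equation}\label{vert.1}
\log\frac{|\varphi(x_0,0)|}{|\varphi(x_0,t_*)|}=4|\re z^3|\,t_*+o(\rho)\qquad\text{as }\rho\to\infty\,,
\end{equation}
uniformly in $z$ and $\xi$.
\end{proposition}

The matrix $B$ contains $u_x$ and cannot be restricted to the line $x=x_0$. We replace it by an exact differential equation for an average of $\varphi$ at scale $\ell$.

\subsection{The averaged equation}
Let $|\zeta|\le\frac18$ and let $v\in L^3(-1,1)$ be real. Denote by $\omega$ the primitive of $v$ with $\int\eta\omega=0$, and put $\Sigma=\sigma e^{2\omega J}$. Let $K$ be the matrix solution of
\[
K_y=\zeta\Sigma K\quad\text{on }[-1,1]\,,\qquad\int\eta K\,dy=\Id\,.
\]
By \eqref{hor2}, $K$ exists, is unique, and $\|K^{\pm1}\|\lesssim1$. We define
\begin{equation}\label{defA}
\A(v)=\int_{-1}^1\Big[(\eta'''+3\zeta^2\eta')K-6\eta\,(\zeta^2vJ+\zeta v^2\Sigma)K-(\eta''v+2\eta v^3)J\Big]\,dy\,.
\end{equation}

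\begin{lemma}\label{ode}
Let $|z|\le2\rho$, $\zeta=\ell z$, $\varphi=\Psi\xi$, and set
\[
w(t)=(\eta_\ell*W)(x_0,t)\,,\quad P(t)=e^{w(t)J}(\eta_\ell*\varphi)(x_0,t)\,,\quad u_\ell(y,t)=u(x_0+\ell y,t)\,.
\]
Then $P$ is absolutely continuous, $|P(t)|\sim|\varphi(x_0,t)|$ for all $t$, and
\begin{equation}\label{ode.1}
P'(t)=\ell^{-3}\A\big(\ell u_\ell(t)\big)P(t)\qquad\text{for almost every }t\,.
\end{equation}
\end{lemma}

\begin{proof}
The comparison of norms follows from \eqref{hor2}. At a time where $u(t)\in L^3_{loc}$, take $v=\ell u_\ell(t)$. Then $\omega(y)=W(x_0+\ell y,t)-w(t)$ and $\Sigma=e^{wJ}Se^{-wJ}$. By \eqref{laxx} and the normalization of $K$,
\begin{equation}\label{ode.2}
e^{w(t)J}\varphi(x_0+\ell y,t)=K(y)P(t)\,,\qquad|y|\le1\,.
\end{equation}
Testing \eqref{laxt} against $\eta_\ell(\cdot-x_0)$ shows that $(\eta_\ell*\varphi)(x_0,\cdot)$ is absolutely continuous. In view of \eqref{ode.2}, its derivative produces the first two terms of \eqref{defA}. By \eqref{defW}, $w'=-\ell^{-3}\int(\eta''v+2\eta v^3)\,dy$, which produces the third.
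\end{proof}

\begin{lemma}\label{expand}
For all real $v\in L^3(-1,1)$,
\begin{equation}\label{expand.1}
\A(v)=-4\zeta^3\sigma+\A_1(v)+\A_2(v,v)+O(\|v\|_{L^3}^3)\,.
\end{equation}
Here $\A_1$ is a bounded linear map with off-diagonal values, $\A_2$ is a bounded bilinear map with diagonal values, and all bounds are uniform in $|\zeta|\le\frac18$. On the constant function $1$,
\begin{equation}\label{expand.2}
\A_1(1)=\begin{pmatrix}0&c_{12}\\c_{21}&0\end{pmatrix},\qquad\A_2(1,1)=d\,\sigma\,,\qquad\text{with}\quad c_{12}c_{21}=8\zeta^3d\,.
\end{equation}
\end{lemma}

\begin{proof}
The maps $v\mapsto\Sigma$ and $v\mapsto K$ are smooth from $L^3$ to $C([-1,1])$. So $\A$ is smooth, and its derivatives are bounded on the unit ball, uniformly in $\zeta$. Taylor's formula gives an expansion to second order with cubic remainder for $\|v\|_{L^3}\le1$. It remains true for $\|v\|_{L^3}\ge1$, because $\Sigma$ and $K$ are bounded and therefore $\|\A(v)\|\lesssim1+\|v\|_{L^3}^3$.

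Changing $v$ into $-v$ conjugates $\Sigma$ and $K$ by $\sigma$. As $\sigma J\sigma=-J$, we get $\A(-v)=\sigma\A(v)\sigma$. Thus the linear term is off-diagonal and the quadratic term is diagonal.

Now consider the constant solution $u=\beta$, with $W=\beta x-2\beta^3t$ and spectral parameter $\zeta$. The equations $\varphi_x=\zeta S\varphi$ and $\varphi_t=B\varphi$ are solved by $\varphi=e^{-WJ}\psi$, where
\[
\psi(x,t)=\exp\Big[\big(x-(4\zeta^2+2\beta^2)t\big)(\zeta\sigma+\beta J)\Big]\xi\,.
\]
The computation of Lemma \ref{ode} applies to this $\varphi$, with $x_0=0$ and with $1$ in place of $\ell$. Since $\eta$ is even, $w(t)=W(0,t)$, and \eqref{ode.2} gives $\psi(0,t)=K(0)P(t)$. It follows from \eqref{ode.1} that
\[
\A(\beta)=-(4\zeta^2+2\beta^2)\,K(0)^{-1}(\zeta\sigma+\beta J)K(0)\,.
\]
For $\beta=0$ the matrix $K$ is diagonal, so $\A(0)=-4\zeta^3\sigma$. For all $\beta$ we have $\tr\A(\beta)=0$, so $\A_2(1,1)=d\sigma$ for some $d$. Finally,
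\[
-\det\A(\beta)=(4\zeta^2+2\beta^2)^2(\zeta^2-\beta^2)=16\zeta^6+O(\beta^4)\,.
\]
By \eqref{expand.1}, the coefficient of $\beta^2$ in $-\det\A(\beta)$ is $c_{12}c_{21}-8\zeta^3d$. It must therefore vanish.
\end{proof}

\subsection{Proof of Proposition \ref{vert}}
We regard all functions of time as functions of $s=t_*-t\in[0,t_*]$, extended by zero, and denote $d/ds$ by a dot. All estimates below are uniform in $z\in\Delta$ and $\xi$. By Lemmas \ref{ode} and \ref{expand},
\[
\dot P=(4z^3\sigma+E)P\,,\qquad E=F+G\,,
\]
where $F=-\ell^{-2}\A_1(u_\ell)$ is off-diagonal, $G=-\ell^{-1}\A_2(u_\ell,u_\ell)+O(U^3)$, and $U=\|u_\ell\|_{L^3(-1,1)}$. From \eqref{leb} we deduce that, as $\rho\to\infty$,
\begin{equation}\label{vert.2}
\|\ell^2F+f\A_1(1)\|_{L^2_s}\to0\,,\qquad\|\ell G+df^2\sigma\|_{L^1_s}\to0\,.
\end{equation}
Moreover $\|F\|+\|G\|\lesssim\rho^2U+\rho U^2+U^3$. By \eqref{leb}, $U^3$ converges in $L^1_s$, so its integrals over intervals of length $\rho^{-3}$ tend uniformly to $0$. H\"older's inequality then gives
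\begin{equation}\label{vert.3}
\delta:=\sup_{s}\int_s^{s+\rho^{-3}}\big(\|F\|+\|G\|\big)\longrightarrow0\,.
\end{equation}

\medskip\noindent\textit{The direction of $P$.}
Let $\Lambda=4z^3$ if $j=1$ and $\Lambda=-4z^3$ if $j=2$. By \eqref{disc}, $\re\Lambda=4|\re z^3|\ge\rho^3$. As long as $P_j\ne0$, the ratio $m=P_k/P_j$ satisfies
\begin{gather}
\dot m=-2\Lambda m+E_{kj}+(G_{kk}-G_{jj})m-E_{jk}m^2\,,\label{vert.4}\\
\dot P_j/P_j=\Lambda+G_{jj}+E_{jk}m\,.\label{vert.5}
\end{gather}
Since $u(t_*)\in L^3_{loc}$, we have $\|\ell u_\ell(t_*)\|_{L^3}\to0$. Hence, at time $t_*$, $\omega=o(1)$ and
\[
K(0)=\Big(\int\eta(y)\cosh(\zeta y)\,dy\Big)^{-1}\Id+o(1)\,.
\]
By \eqref{ode.2}, $K(0)P=e^{-\omega(0)J}\psi(x_0,t_*)$ at that time. The hypothesis on $\psi$ thus gives $|m|\le1$ at $s=0$, for $\rho$ large.

Let $\kappa(s)=e^{-2\rho^3s}1_{s\ge0}$. As long as $|m|\le2$, Duhamel's formula for \eqref{vert.4} and \eqref{vert.3} yield
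\begin{equation}\label{vert.6}
|m|\le\kappa+C\,\kappa*\big(\|F\|+\|G\|\big)\le\kappa+C\delta\,.
\end{equation}
Since $P$ does not vanish, a continuity argument shows that, for $\rho$ large, $P_j\neq0$, $|m|\le2$ and \eqref{vert.6} hold on all of $[0,t_*]$. In particular $|P_j|\sim|P|\sim|\varphi(x_0,\cdot)|$. In view of \eqref{vert.5}, it remains to prove that
\begin{equation}\label{vert.7}
\int_0^{t_*}(G_{jj}+G_{jk}m+F_{jk}m)\,ds=o(\rho)\,.
\end{equation}

\medskip\noindent\textit{The error terms.}
By \eqref{vert.2}, $\int\|G\|\lesssim\rho$. So \eqref{vert.3} and \eqref{vert.6} give $\int|G_{jk}m|\lesssim\delta\rho$. Next, write $m=m_1+m_2$ with
\[
m_1(s)=\int_0^se^{-2\Lambda(s-s')}F_{kj}(s')\,ds'\,.
\]
Young's inequality and \eqref{vert.2} give $\int\|F\||m_1|\lesssim\rho^{-3}\|F\|_{L^2_s}^2\lesssim\rho$. By \eqref{vert.4} and $|m|\le2$,
\[
|m_2|\lesssim\kappa+\kappa*\big(\|G\|+\|F\||m|\big)\,.
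\]
We multiply by $\|F\|$ and integrate. As $\sup_{s'}\int\kappa(s-s')\|F(s)\|\,ds\lesssim\delta$, we obtain
\[
\int\|F\||m_2|\lesssim\delta\Big(1+\int\|G\|+\int\|F\||m_1|+\int\|F\||m_2|\Big)\,.
\]
The last term can be absorbed, and so $\int\|F\||m_2|\lesssim\delta\rho=o(\rho)$.

\medskip\noindent\textit{The main terms.}
The kernel $2\Lambda e^{-2\Lambda s}1_{s\ge0}$ has integral $1$ and is bounded by $C\rho^3\kappa$. It is thus an approximate identity, and \eqref{vert.2} implies $\|2\Lambda\ell^2m_1+c_{kj}f\|_{L^2_s}\to0$. Therefore
\[
\int_0^{t_*}(G_{jj}+F_{jk}m_1)\,ds=\Big(-\frac{d\,\sigma_{jj}}\ell+\frac{c_{12}c_{21}}{2\Lambda\ell^4}\Big)\int_0^{t_*}f^2\,ds+o(\rho)\,.
\]
Since $2\Lambda\ell^3=8\zeta^3\sigma_{jj}$ and $\sigma_{jj}=\pm1$, the bracket vanishes by \eqref{expand.2}. This proves \eqref{vert.7}. \qed

\section{Proof of Theorem \ref{main}}\label{Secmain}

\subsection{Uniqueness}
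Let $u$ and $\widetilde u$ be two weak solutions with subquadratic growth and the same datum. Objects associated with $\widetilde u$ carry a tilde. By Proposition \ref{Psi} (d), we may assume that $\Psi=\widetilde\Psi$ at $t=0$.

Fix $\gamma\in(1,2)$ strictly larger than the two exponents in \eqref{growth}. The sum over dyadic $L\ge1$ of $L^{-\gamma}\int_{-L}^L(u^2+\widetilde u^2)\,dx$ is integrable in time. So for almost every $t_*$, the functions $u(t_*)$ and $\widetilde u(t_*)$ belong to $L^3_{loc}$ and satisfy the hypothesis of Proposition \ref{weyl}. Fix such a time $t_*$, and a Lebesgue position $x_0$ of both solutions. The properties that we use are invariant under translation, so we may take $x_0=0$. Define
\[
D(x;z)=\widetilde\Psi(x,t_*;z)\Psi(x,t_*;z)^{-1}\,,\qquad D(z)=D(0;z)\,.
\]
The function $D(z)$ is entire, has determinant $1$, is unitary on $i\R$, and equals $\Id$ at $z=0$. We shall prove that it is constant. Constants may now depend on $u$, $\widetilde u$, $x_0$, $t_*$ and $T$.

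\medskip\noindent\textit{Step 1. Rough bounds.}
Since $\Psi=\widetilde\Psi$ at $t=0$, estimate \eqref{crude} gives, for $|z|\le2\rho$,
\begin{equation}\label{main.1}
\log\|D(x;z)^{\pm1}\|\lesssim\rho^3+\rho^2\int_0^T\!\!\int_{x-\ell}^{x+\ell}(u^2+\widetilde u^2)\,.
\end{equation}
In particular
\begin{equation}\label{main.2}
\log\|D(z)^{\pm1}\|\lesssim1+|z|^3\,.
\end{equation}
Let $R\sim\rho^\alpha$ be as in Proposition \ref{weyl}. We average the right-hand side of \eqref{main.1} over $R\le\pm x\le\frac{11}{10}R$ and use \eqref{growth}. This provides points $x^\pm$ in these two intervals such that
\begin{equation}\label{main.3}
\log\|D(x^\pm;z)\|\lesssim\rho^3+\rho R^{\gamma-1}=o(\rho R)\,,
\end{equation}
where we used $\alpha>2$ and $\gamma<2$.

\medskip\noindent\textit{Step 2. The two solutions have the same decaying vectors.}
Let $\mathcal N$ and $\widetilde{\mathcal N}$ be the exceptional sets of Proposition \ref{weyl} for $u(t_*)$ and $\widetilde u(t_*)$. Let $z\in\Delta\setminus(\mathcal N\cup\widetilde{\mathcal N})$ and $\lambda=\re z$. By part (a) of that proposition and \eqref{ZS}, there are $\xi^\pm\in\C^2$ such that $\varphi^\pm=\Psi\xi^\pm$ satisfy
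\[
|\varphi^\pm(0,t_*)|=1\,,\qquad|\varphi^\pm(\pm R,t_*)|\le e^{-\frac9{10}\lambda R}\,.
\]
Put $\widetilde\varphi^\pm=\widetilde\Psi\xi^\pm$, so that $\widetilde\varphi^\pm(x,t_*)=D(x;z)\varphi^\pm(x,t_*)$. We go from $\pm R$ to $x^\pm$ by \eqref{hor}, apply \eqref{main.3}, and return by \eqref{hor}. This gives
\[
|\widetilde\varphi^\pm(\pm R,t_*)|\le e^{-\frac7{10}\lambda R+o(\rho R)}\,.
\]
On the other hand, $|\widetilde\varphi^\pm(0,t_*)|\ge e^{-C\rho^3}=e^{-o(\rho R)}$ by \eqref{main.2}. For $\rho$ large, Proposition \ref{weyl} (b) therefore applies to $\psi^\pm=e^{WJ}\varphi^\pm$ and to $\widetilde\psi^\pm=e^{\widetilde WJ}\widetilde\varphi^\pm$. At the point $(0,t_*)$,
\begin{equation}\label{main.4}
|\psi^-_2|\le\tfrac12|\psi^-_1|\,,\quad|\psi^+_1|\le\tfrac12|\psi^+_2|\,,\quad|\widetilde\psi^-_2|\le\tfrac12|\widetilde\psi^-_1|\,,\quad|\widetilde\psi^+_1|\le\tfrac12|\widetilde\psi^+_2|\,.
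\end{equation}
Hence each of the two pairs of vectors is uniformly transverse. Since $\det D=1$, we get, still at $(0,t_*)$,
\begin{equation}\label{main.5}
\begin{gathered}
|\widetilde\varphi^-||\widetilde\varphi^+|\sim|\det(\widetilde\varphi^-,\widetilde\varphi^+)|=|\det(\varphi^-,\varphi^+)|\sim1\,,\\
\|D(z)\|\lesssim|\widetilde\varphi^-|+|\widetilde\varphi^+|\,.
\end{gathered}
\end{equation}

\medskip\noindent\textit{Step 3. Growth on three rays.}
By \eqref{main.4}, Proposition \ref{vert} applies to $\varphi^-$ and $\widetilde\varphi^-$ if $\theta=0$, and to $\varphi^+$ and $\widetilde\varphi^+$ if $\theta=\pm\frac\pi4$. In either case the two functions agree at $t=0$. Subtracting the two identities \eqref{vert.1}, we see that one of the two numbers $\log|\widetilde\varphi^\pm(0,t_*)|$ is $o(\rho)$. By \eqref{main.5}, so is the other, and
\[
\log\|D(z)\|=o(\rho)\qquad\text{uniformly on }\Delta\setminus(\mathcal N\cup\widetilde{\mathcal N})\,.
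\]
The remaining part of $\Delta$ has proportion at most $2\rho^{-3}$, and there we use \eqref{main.2}. Since $\log\|D\|$ is subharmonic,
\begin{equation}\label{main.6}
\log\|D(\rho e^{i\theta})\|\le\frac1{|\Delta|}\int_\Delta\log\|D\|=o(\rho)\,,\qquad\theta\in\{0,\pm\tfrac\pi4\}\,.
\end{equation}

\medskip\noindent\textit{Step 4. Conclusion.}
Let $\eps>0$. By \eqref{main.6} and unitarity on $i\R$, the function $e^{-\eps z}D(z)$ is bounded on the five rays $\arg z\in\{0,\pm\frac\pi4,\pm\frac\pi2\}$. These rays divide the right half-plane into sectors of opening $\frac\pi4$, and by \eqref{main.2} the function has order at most $3<4$. By the Phragm\'en-Lindel\"of principle it is bounded in each sector, and so in the half-plane. It is then bounded by its supremum on $i\R$, which is $1$. Letting $\eps\to0$, we obtain $\|D(z)\|\le1$ for $\re z\ge0$.

As $\det D=1$, the matrix $D(z)$ is unitary in the whole half-plane. There $D^*=D^{-1}$ is both holomorphic and antiholomorphic. So $D$ is constant, equal to $\Id$.

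We have shown that $\Psi=\widetilde\Psi$ at almost every $(x_0,t_*)$, and therefore everywhere by continuity. By Proposition \ref{Psi} (b), $S(t)=\widetilde S(t)$ for almost every $t$. Since $S_x=2uSJ$, we conclude that $u=\widetilde u$. \qed

\subsection{Proof of Corollary \ref{cor}}
\textit{The line.} By \cite[Theorem 1.1]{HKV}, the Schwartz flow extends to a jointly continuous map $\R\times H^s\to H^s$ for every $s>-\frac12$. We only have to check that its trajectories are weak solutions with subquadratic growth. For this we may assume $s<\frac12$. By \cite[Theorem 1.3]{HKV}, the data-to-solution map is then continuous from $H^s$ to the space with norm
\[
\sup_{y\in\R}\big\|\operatorname{sech}^6\big(\tfrac{x-y}{99}\big)u\big\|_{L^2([-1,1];H^{s+1}_x)}\,,
\]
and by iteration the same holds on $[0,T]$. This gives \eqref{growth} with $\gamma=1$. By interpolation with $C_tH^s$, Schwartz approximations converge in $L^3_tH^{s+2/3}_{loc}\subset L^3_{loc}$. Hence \eqref{weak} holds, and Theorem \ref{main} applies.

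\medskip\noindent\textit{The circle.} Uniqueness follows from Theorem \ref{main}. By periodicity and \eqref{defW}, $W(x+1,t)=W(x,t)+\mu$ for a constant $\mu$. With the notation of the proof of Proposition \ref{Psi}, let $\mathcal M^\eps(t)=e^{\mu J}\Psi^\eps(1,t)\Psi^\eps(0,t)^{-1}$. Since $B^\eps(1,t)=e^{-\mu J}B^\eps(0,t)e^{\mu J}$, equation \eqref{Psi.1} gives
\[
\partial_t\mathcal M^\eps=[B^\eps(0,t),\mathcal M^\eps]+e^{\mu J}\mathcal E^\eps(1,t)e^{-\mu J}\mathcal M^\eps\,.
\]
We take the trace and let $\eps\to0$. It follows that $\tr\big(e^{\mu J}\Psi(1,t)\Psi(0,t)^{-1}\big)$ does not depend on $t$. If $q=u(t)\in L^2(\T)$, this number is the trace of the transfer matrix $H$ of \eqref{ZSq} over one period.

Let $z\to+\infty$ along the real axis, and use Lemma \ref{trans} with $L=1$. By \eqref{trans.1} and \eqref{volt}, $2zb\to-q$ in $L^2$ and $b(0)=o(z^{-1/2})$. Thus
\[
e^{-z}H_{11}=1-\frac1{2z}\int_\T q^2+o(z^{-1})\,,\qquad e^{-z}H_{21}=o(z^{-1/2})\,.
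\]
The reflection $\psi\mapsto J\psi(-\cdot)$ gives in the same way $e^{-z}H_{12}=o(z^{-1/2})$. Then $\det H=1$ implies $e^{-z}H_{22}=o(z^{-1})$. So $\tr H$ determines $\int_\T q^2$.

Consequently $\|u(t)\|_{L^2(\T)}$ takes a single value on the set of times where it is finite. This set has full measure. Since $u\in C([0,T];\mathcal D')$, it is all of $[0,T]$, and $u$ is weakly continuous in $L^2(\T)$. The norm being constant, $u$ is strongly continuous. \qed

\section{Stability without a priori bounds}\label{Secstab}

We now prove Theorem \ref{stab}. Here the decay at infinity lets Jost solutions take the place of Propositions \ref{weyl} and \ref{vert}. Implicit constants in this section are absolute.

\subsection{Evolution of the Jost solutions}
Let $W=\int_{-\infty}^xv$. Then $W_t+v_{xx}+2v^3=r$, and $W\to\mu:=\int u_0$ as $x\to+\infty$. Define $S$ and $B$ by \eqref{SB}, with $v$ in place of $u$. For $\re z\ge0$, let $\varphi^\pm$ be the Jost solutions of \eqref{laxx}, characterized by
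\[
\lim_{x\to-\infty}e^{-zx}\varphi^-=e_1\,,\qquad\lim_{x\to+\infty}e^{zx}\varphi^+=e^{-\mu J}e_2\,.
\]
They are obtained from Volterra equations such as \eqref{volt} on a half-line. These equations show that $\partial_t(e^{\pm zx}\varphi^\pm)\to0$ as $x\to\pm\infty$, and that $\det(\varphi^-,\varphi^+)\to1$ as $|z|\to\infty$ in the closed half-plane (see \cite{AKNS}). Choose $\rho_0=\rho_0(u_0)\ge1$ such that $|\det(\varphi^-,\varphi^+)|\ge\frac12$ at $t=0$ for $|z|\ge\rho_0$.

By \eqref{hor}, $|e^{\pm zx}\varphi^\pm|\le1$ everywhere, whatever the size of $v$. The function $\chi^\pm=(\partial_t-B\pm4z^3)\varphi^\pm$ satisfies $e^{\pm zx}\chi^\pm\to0$ as $x\to\pm\infty$. By \eqref{defect}, it solves $(\partial_x-zS)\chi^\pm=2zrSJ\varphi^\pm$. Integrating from $\pm\infty$ and using \eqref{hor}, we get
\begin{equation}\label{stab.2}
|e^{\pm zx}\chi^\pm(x,t)|\le2|z|\,\|r(t)\|_{L^1}\,.
\end{equation}

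Set
\[
\rho=\Big(\frac{|\log\eps|}{32T}\Big)^{1/3},\qquad N=e^{4\rho^3T}=\eps^{-1/8}\,.
\]
We take $\eps_0$ so small that $\rho\ge\rho_0$ and $\rho N^4\eps=\rho\sqrt\eps$ is less than a small absolute constant. Fix $x\in\R$. For $|z|=\rho$ with $\re z\ge0$, consider the matrix with columns
\[
Y(t)=\big(e^{-zx-4z^3t}\varphi^-(x,t),\ e^{zx+4z^3t}\varphi^+(x,t)\big)\,.
\]
Then $\|Y\|\lesssim N$, and by \eqref{stab.2},
\[
Y'=BY+Z\,,\qquad\int_0^T\|Z\|\,dt\lesssim\rho N\eps\,.
\]
Since $\tr B=0$, the determinant of $Y$ varies by $O(\rho N^2\eps)$. Hence $|\det Y|\ge\frac14$ and $\|Y^{-1}\|\lesssim N$ on $[0,T]$.

Let $V(x,t;z)$ solve $V_t=BV$ with $V=\Id$ at $t=0$. It is entire in $z$. The matrix $X=Y^{-1}VY(0)$ solves $X'=-Y^{-1}ZX$ with $X(0)=\Id$. By Gronwall's lemma,
\begin{equation}\label{stab.3}
V=YX\,Y(0)^{-1}\,,\qquad\|X-\Id\|\lesssim\rho N^2\eps\,.
\end{equation}

\subsection{Proof of Theorem \ref{stab}}
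The same construction applies to $u$, with $r=0$ and thus $X=\Id$. We distinguish the two cases by the subscripts $v$ and $u$. Since $Y_v(0)=Y_u(0)$, the entire function $D=V_vV_u^{-1}$ satisfies, for $|z|=\rho$ and $\re z\ge0$,
\[
D=Y_vY_u^{-1}+Y_v(X-\Id)Y_u^{-1}\,.
\]
The factors $e^{\pm4z^3t}$ cancel in the first term, which is therefore $O(1)$. The second is $O(\rho N^4\eps)=O(1)$ by \eqref{stab.3}. Since $B(-z)=JB(z)J^{-1}$, the bound $\|D\|\lesssim1$ extends to the whole circle $|z|=\rho$. Cauchy's estimate gives
\begin{equation}\label{stab.4}
\|\partial_zD(x,t;0)\|\lesssim\rho^{-1}\qquad\text{for all }(x,t)\,.
\end{equation}

Let $B^1$ be the coefficient of $z$ in $B$. Then $\partial_zD(x,t;0)=\int_0^t(B^1_v-B^1_u)\,dt'$. The terms of order $z$ in \eqref{curv} give $\partial_xB^1=S_t-2rSJ$, so that
\[
\partial_x\partial_zD(x,t;0)=S_v(x,t)-S_u(x,t)-2\int_0^trS_vJ\,dt'\,.
\]
Integrating in $x$ and using \eqref{stab.4}, we obtain
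\[
\sup_{x,t}\Big\|\int_{-\infty}^x(S_v-S_u)(y,t)\,dy\Big\|\lesssim\rho^{-1}+\eps\lesssim\rho^{-1}\,.
\]
Finally, $4\sin^2(W_v-W_u)=\tr\big(S_u(S_u-S_v)\big)$ and $\|\partial_xS_u\|=2|u|$. An integration by parts yields
\[
\int_\R\sin^2(W_v-W_u)\,dx\lesssim\rho^{-1}\big(1+\|u(t)\|_{L^1}\big)\,.
\]
By the choice of $\rho$, this is \eqref{stab.1}. \qed

\end{document}
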